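\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\dd}{\mathsf d}
\newcommand{\ee}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\pf}{\noindent\textbf{Proof}\ }
\newcommand{\epf}{\hfill$\Box$\medskip}

\begin{document}
\title{Pointwise local equilibrium in the fluid phase\\ of condensing zero range processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Above a critical density, condensing zero range processes (ZRPs) separate into a fluid and a condensate. They are not attractive in general, and the usual methods describe their local statistics only after a macroscopic average. We consider the symmetric ZRP on the torus, in any dimension, with jump rates $g(k)=1+O(1/k)$. It starts from a deterministic configuration whose macroscopic profile is bounded and may be supercritical. We prove that local equilibrium holds at every point of the fluid region of the saturated filtration equation. At a fixed time, the law of the configuration in a box of polynomial size approaches the grand canonical measure in total variation, at a polynomial rate. We also prove that block densities in the fluid obey a law of large numbers with an almost optimal error, down to a single site. In particular no site in the fluid carries more than $N^\ee$ particles, even where a condensate has melted, while clusters of polynomial size exist wherever the density is supercritical. The proof carries a local relative entropy bound from the macroscopic scale down to small mesoscopic scales.
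\end{abstract}
\tableofcontents

\section{Introduction}

In a symmetric zero range process (ZRP) on the discrete torus $\T_N^d$, a site with $k$ particles sends one of them to each neighbour at rate $g(k)$. The equilibrium states are product measures $\nu_\rho$ indexed by the density. If $\eta_t(x)$ is the number of particles at $x$ at time $t$, the empirical density
\[
\pi^N_t=\frac1{N^d}\sum_{x\in\T_N^d}\eta_t(x)\delta_{x/N}
\]
is expected to follow, on times of order $N^2$, the equation $\partial_t\rho=\Delta\Phi(\rho)$, where $\Phi(\rho)$ is the mean jump rate under $\nu_\rho$. The physical reason is the hypothesis of \emph{local equilibrium}: around each site $x$ and at each time $t$, the configuration should be distributed approximately as $\nu_{\rho(t/N^2,x/N)}$. The entropy methods of \cite{GPV,Yau} verify this only after averaging over a macroscopic region.

For rates such as $g(k)=1+b/k$ with $b>2$, the family $\nu_\rho$ ends at a finite critical density $\rho_c$, and the excess mass forms clusters \cite{Evans,GSS}. One then expects the same equation, with $\Phi$ constant above $\rho_c$; see also \cite{SH}. Stamatakis \cite{Stam} proved this for smooth subcritical profiles. Loulakis and Stamatakis \cite{LS}, whose article is our starting point, allowed general profiles. They showed that the limit points are generalized Young-measure-valued solutions, and that the equation for the density closes if a two-blocks estimate holds. The obstacle they identify is that small blocks may contain condensed mass in a region that looks fluid to large blocks.

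Local equilibrium at a prescribed point is a much stronger statement than a hydrodynamic limit. For attractive systems it was proved by Landim \cite{Landim}, using monotone couplings; see \cite[Chapter 9]{KL}. Without attractiveness or duality, the closest results we know are the following. Kosygina \cite{Kos} and Fathi \cite{Fathi} obtained local Gibbs behaviour at a fixed time, in the sense of entropy per site. Jara, Landim and Sethuraman \cite{JLS} proved a time-averaged replacement at the position of a tagged particle, in dimension one and for linearly growing rates. The method of \cite{JM,LSe} gives sharp bounds on the total relative entropy, of order $N^{d-2}$ for $d\ge3$, for exclusion dynamics with smooth profiles. Quantitative hydrodynamic limits for attractive ZRPs are obtained in \cite{MMM}. A global entropy bound does not prevent the entropy from concentrating near the site of interest. For condensing ZRPs this can really happen: if $d\geq3$, a cluster of order $N^2$ particles is invisible in $\pi^N$ and lives for a macroscopic time.

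In this article we prove pointwise local equilibrium for condensing ZRPs, in every dimension and throughout the fluid phase (Theorem \ref{thm:LE}). The initial configuration is deterministic, its profile may be supercritical, and the point under consideration may have belonged to the condensed phase earlier. We also show that the fluid contains no clusters and that its block densities are correct at all small scales (Theorem \ref{thm:LLN}). We are not aware of such results in the literature, even for smooth subcritical profiles of the Evans model.

The proof starts from a hydrodynamic limit with a polynomial rate, which controls the system at a scale slightly below $N$. We then lower the scale by repeating four steps.
\begin{enumerate}
\item If the jump rate averaged at scale $\ell$ is subcritical, a discrete maximum principle shows that all clusters with a lifetime longer than $\ell^2$ have evaporated.
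\item Without such clusters, the entropy in a box is bounded by $\ell^2$ times the Dirichlet form, plus the deviation of the averaged jump rate.
\item A local entropy production inequality then bounds both the entropy and the Dirichlet form. It has no error proportional to the surface of the box.
\item These bounds show that the density solves a linear heat equation with a small source. This controls the jump rate at a smaller scale.
\end{enumerate}
At the end the entropy of a box of polynomial size is $N^{o(1)}$. The analyticity of the equilibrium semigroup removes the remaining time average.

Several of the ideas come from elsewhere. The descent through scales is modelled on regularity theory in homogenization \cite{AL}, and a Caccioppoli inequality for particle systems appears in \cite{GGM}. Negative Sobolev norms were used for hydrodynamic limits in \cite{CY,GOVW}. Weighted sums of local entropies go back to Fritz \cite{Fritz}; see also the cut-off estimate in \cite{JLQY}. Our one-block estimates use Stein's equation for birth and death chains \cite{BX}. The notion of stochastic domination is taken from random matrix theory \cite{EY}, and the use of interpolation for symmetric Markov semigroups from \cite{Stein}.

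\paragraph{Plan of the paper:} Section \ref{sec:prel} describes the model, the hydrodynamic equation and the initial configurations. Section \ref{sec:main} contains the main results. In Section \ref{sec:tools} we prove the inequalities between local entropies and local Dirichlet forms. Section \ref{sec:proofs} contains the proofs of the main results. Standard facts on heat kernels and relative entropy are listed in the appendix.

\section{Preliminaries}\label{sec:prel}

\subsection{Zero range processes}

We assume that the local jump rate $g\colon\Z_+\to\mathbb R_+$ satisfies, for some $b\ge0$,
\begin{equation}\label{g}
g(0)=0,\qquad g(k)>0\quad\text{and}\quad|g(k)-1|\le b/k\quad\text{for }k\ge1 .
\end{equation}
No monotonicity is assumed. The Evans model is the case $g(k)=1+b/k$. The ZRP has generator
\[
L_Nf(\eta)=\sum_{x\in\T_N^d}\sum_{y\sim x}g(\eta(x))\{f(\eta-\delta_x+\delta_y)-f(\eta)\}.
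\]
We do not rescale time, so the macroscopic time is $t/N^2$. We write $g_t(x)=g(\eta_t(x))$. On lattice functions $\nabla$ and $\Delta$ denote the discrete gradient and Laplacian. The drift of $\eta_t(x)$ is $\Delta g_t(x)$.

For $0<\ph<1$ let $\bar\nu_\ph(k)$ be the probability on $\Z_+$ proportional to $\ph^k/g!(k)$, where $g!(k)=g(1)\cdots g(k)$. Product measures with this marginal are denoted by the same symbol. By \eqref{g},
\begin{equation}\label{ratio}
g(k+1)\bar\nu_\ph(k+1)=\ph\bar\nu_\ph(k),\qquad \bar\nu_\ph(k+i)\le C(1+i)^{C}\ph^i\,\bar\nu_\ph(k),
\end{equation}
with $C$ depending only on $g$. The mean $R(\ph)$ of $\bar\nu_\ph$ increases to the critical density $\rho_c\in(0,\infty]$ as $\ph\uparrow1$. Let $\Phi$ be the inverse of $R$, extended by $\Phi(0)=0$ and by $\Phi=1$ on $[\rho_c,\infty)$, and put $\nu_\rho=\bar\nu_{\Phi(\rho)}$. The function $\Phi$ is non-decreasing and Lipschitz. On $(0,\rho_c)$ it is smooth, and $\Phi'(\rho)=\Phi(\rho)/\mathrm{Var}_{\nu_\rho}(\eta(0))$; see \cite{KL,LS}.

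We use the cubes $I_\ell(x)=x+\{1,\dots,\ell\}^d$ and $B_n(x)=x+\{-n,\dots,n\}^d$. For a lattice function $F$, we denote by $F^\ell(x)$ its average over $I_\ell(x)$. We write $\eta(I)$ for the number of particles in $I$.

\subsection{The hydrodynamic equation}

Let $\rho_0\colon\T^d\to\mathbb R_+$ be bounded and measurable. The saturated filtration equation
\begin{equation}\label{pde}
\partial_t\rho=\Delta\Phi(\rho),\qquad\rho(0,\cdot)=\rho_0,
\end{equation}
has a unique bounded distributional solution, which we take weakly continuous in time. It satisfies $0\le\rho\le\|\rho_0\|_\infty$ and $\nabla\Phi(\rho)\in L^2((0,T)\times\T^d)$ for all $T$; see \cite{BC,Vaz}.

The \emph{fluid set} $\F$ is the open set of points of $(0,\infty)\times\T^d$ that have a neighbourhood in which $\rho$ takes values a.e.\ in a compact subset of $(0,\rho_c)$. In such a neighbourhood \eqref{pde} is uniformly parabolic, so $\rho$ is smooth on $\F$ \cite{LSU}. If $\rho_0$ takes values in a compact subset of $(0,\rho_c)$, then $\F=(0,\infty)\times\T^d$.

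We put $\rho_N(t,x)=\rho(t/N^2,x/N)$. For a macroscopic set $\K$ we put $\K_N=\{(t,x):(t/N^2,x/N)\in\K\}$.

\subsection{Assumptions on the initial configurations}

The process starts from a configuration $\eta_0=\eta_0^N$ such that, for some $\alpha\in(0,1/4]$,
\begin{align}
\Big|\int F\,d\pi_0^N-\int F\rho_0\,du\Big|&\le N^{-\alpha}&&\text{whenever }|F|\le1\text{ and }\mathrm{Lip}(F)\le1,\label{I1}\\
\eta_0(I)&\le j^d\log^2N+j^{d-2}N^{2-\alpha}&&\text{for every cube $I$ of side }j\le N.\label{I2}
\end{align}
Condition \eqref{I2} holds if $\eta_0\le\log^2N$. It also allows sparse clusters with up to $N^{2-\alpha}$ particles.

All our estimates are uniform over such configurations. They therefore extend to initial distributions under which \eqref{I1} and \eqref{I2} fail with probability $O(N^{-q})$ for every $q$. An example is given by independent occupation numbers that have a uniformly bounded exponential moment and whose means are the cell averages of $\rho_0$.

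\section{Main results on condensing ZRPs}\label{sec:main}

In all the statements we assume \eqref{g}, \eqref{I1} and \eqref{I2}. The dimension $d\geq1$ is arbitrary, and $\gamma>0$ is an exponent that depends only on $g$, $d$ and $\alpha$.

\begin{theorem}[Pointwise local equilibrium]\label{thm:LE}
Let $\K\subset\F$ be compact and let $n=\lfloor N^\gamma\rfloor$. For all large $N$,
\[
\sup_{(t,x)\in\K_N}\big\|\mathrm{Law}\big(\eta_t|_{B_n(x)}\big)-\nu_{\rho_N(t,x)}\big\|_{TV}\le N^{-\gamma}.
\]
\end{theorem}

\begin{theorem}[Local law of large numbers]\label{thm:LLN}
Let $\K\subset\F$ be compact and let $\ee,q>0$. For all large $N$, with probability at least $1-N^{-q}$,
\[
|\eta^\ell_t(x)-\rho_N(t,x)|\le N^\ee\ell^{-d/2}\qquad\text{for all }(t,x)\in\K_N\text{ and all }1\le\ell\le N^\gamma .
\]
In particular, $\sup_{\K_N}\eta_t(x)\le N^\ee$ with probability at least $1-N^{-q}$ for all large $N$.
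\end{theorem}

Up to the factor $N^\ee$, the error is that of the central limit theorem in equilibrium. The two theorems give a replacement lemma at a single point, with no restriction to sublinear functions.

\begin{cor}\label{cor}
Let $\Psi$ be a cylinder function of polynomial growth, let $\tau_x$ denote translation by $x$, and let $\K\subset\F$ be compact. For all large $N$ and all $(t,x)\in\K_N$,
\[
\Big|\E\,\tau_x\Psi(\eta_t)-\int\Psi\,d\nu_{\rho_N(t,x)}\Big|\le N^{-\gamma/2}.
\]
\end{cor}

In particular $\E|\eta_t^\ell(x)-\rho_N(t,x)|\to0$ uniformly on $\K_N$, as $N\to\infty$ and then $\ell\to\infty$. So over $\F$ the generalized Young measures of \cite{LS} have no singular part, and their regular part is $\delta_{\rho(t,u)}$.

The next statement concerns the whole torus. Part (a) is the macroscopic input of the proof. Part (b) shows that the conclusion of Theorem \ref{thm:LLN} fails wherever the density is supercritical.

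\begin{prop}\label{prop:global}
Let $T,q>0$, and let $O\subset(0,T)\times\T^d$ be open. For all large $N$ the following holds with probability at least $1-N^{-q}$.
\begin{itemize}
\item[(a)] $|\int F\,d\pi^N_{tN^2}-\int F\rho(t,\cdot)\,du|\le N^{-\gamma}$ for all $t\le T$ and all $F$ as in \eqref{I1}.
\item[(b)] If $\rho>\rho_c$ on a subset of $O$ of positive measure, then $\sup_{O_N}\eta_t(x)>N^\gamma$.
\end{itemize}
\end{prop}

The exponent $2$ in \eqref{I2} cannot be increased. For $d\ge3$, adding $CN^2$ particles at one site changes $\pi^N_0$ by $O(N^{-1})$. Since $g$ is bounded, for large $C$ that site still holds of order $N^2$ particles at time $TN^2$. We make no claim about pointwise local equilibrium outside $\F$, and we do not treat rates that converge more slowly than in \eqref{g}.

\section{Local entropies and Dirichlet forms}\label{sec:tools}

\subsection{Stochastic domination and tilted laws}

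Fix $T$, and let $P$ be the law of the ZRP on $[0,TN^2]$. The state space is finite, and the number of particles is at most $CN^d$. Constants $C,c>0$ do not depend on $N$.

A quantity is \emph{negligible} if it is $O(N^{-q})$ for every $q$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We write $X\prec Y$ if, for each $\ee>0$, $|X|\le N^\ee Y$ w.o.p. The same notation is used for deterministic quantities. These relations are uniform in the parameters involved, so they survive polynomially many unions. By Freedman's inequality, a martingale started from $0$ with jumps at most $J$ and predictable quadratic variation at most $V$ has supremum $\prec J+V^{1/2}$.

A \emph{tilt} is a law $Q=P(\cdot\,|A)$, where $A=A_N$ is an event with $P(A)\ge N^{-q}$ for some fixed $q$. An estimate \emph{for all tilts} is understood to be uniform in $A$ for each $q$. The law $P$ itself is a tilt.

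\begin{lemma}\label{lem:tilt}
Let $0\le X\le N^C$, and let $Y\ge N^{-C}$ be deterministic. Then $X\prec Y$ if and only if $\E_QX\prec Y$ for all tilts $Q$.
\end{lemma}
\pf If $X\prec Y$, then $\{X>N^\ee Y\}$ has negligible probability under every tilt. Conversely, if this event has probability at least $N^{-q}$ along a subsequence, then conditioning on it gives $\E_QX>N^\ee Y$. \epf

In the rest of this section $Q$ is a tilt, $\mu$ is the law of $\eta=\eta_t$ under $Q$, and $\E=\E_Q$. We fix $\ph$ in a compact subset of $(0,1)$ and put $\nu=\bar\nu_\ph$. For a set $B$ of sites, $\mu_B$ is the marginal of $\mu$, and $H(B)=H_t(B)$ is its relative entropy with respect to $\nu$.

\subsection{Integration by parts}

For $x\in B$ define a finite measure on $\Z_+^B$ by $\mu_B^x(\xi)=g(\xi(x)+1)\mu_B(\xi+\delta_x)$. Thus $\mu^x_B(F)=\E[g(\eta(x))F(\eta-\delta_x)]$. Put
\[
\dd_B(x,y)^2=\sum_\xi\Big(\sqrt{\mu_B^x(\xi)}-\sqrt{\mu_B^y(\xi)}\Big)^2,\qquad D(B)=D_t(B)=\sum_{\text{bonds }\{x,y\}\subset B}\dd_B(x,y)^2 .
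\]
The squared Hellinger distance is jointly convex and decreases when marginals are taken. Hence $\dd_B$ is a pseudometric that increases with $B$. Both $H$ and $D$ are increasing in $B$, superadditive over disjoint sets, and bounded by $CN^d$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{ibp}
|\mu^x_B(F)-\mu^y_B(F)|\le\dd_B(x,y)\{2\mu_B^x(F^2)+2\mu_B^y(F^2)\}^{1/2}.
\end{equation}
Let $I$ be a cube of side $\ell$, and let $B=B_n(x)$ and $B^+=B_{n+\ell}(x)$. Joining sites by coordinate paths and using the triangle inequality gives
\begin{equation}\label{paths}
\frac1{\ell^{2d}}\sum_{y,z\in I}\dd_I(y,z)^2\le C\ell^{2-d}D(I),\qquad
\sum_{y\in B}\frac1{\ell^d}\sum_{z\in I_\ell(y)}\dd_{B^+}(y,z)^2\le C\ell^2D(B^+).
\end{equation}

For a cube $I$ and $f\colon\Z_+\to\mathbb R$, let $\av f=\av f_I$ be the average of $f(\eta(y))$ over $y\in I$. Define
\[
S_\psi=\av{g(k)\psi(k-1)}-\av g\av\psi ,
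\]
where $k$ is the dummy variable and $g(0)\psi(-1)=0$. If $\psi$ solves Stein's equation
\begin{equation}\label{stein}
g(k)\psi(k-1)-\ph\psi(k)=f(k),\qquad\text{then}\qquad \av f=S_\psi+(\av g-\ph)\av\psi .
\end{equation}
By \eqref{ratio}, when $\bar\nu_\ph(f)=0$ a solution is
\begin{equation}\label{sol}
\psi(k)=\frac1{\ph\bar\nu_\ph(k)}\sum_{i>k}f(i)\bar\nu_\ph(i),\qquad
|\psi(k)|\le C\sum_{i\ge1}(1+i)^C\ph^{i-1}|f(k+i)| .
\end{equation}
This solution is non-negative if $f$ is non-decreasing.

\begin{lemma}\label{lem:stein}
If $I$ has side $n$, then $\E S_\psi^2\le C\|\psi\|_\infty^2\{n^{-d}+n^{2-d}D(I)\}$.
\end{lemma}
\pf Let $\|\psi\|_\infty=1$ and $S=S_\psi$. Then $S$ is the average over $y,z\in I$ of
\[
g(\eta(y))\psi(\eta(y)-1)-g(\eta(z))\psi(\eta(y)).
\]
It is bounded, and removing one particle changes it by $O(n^{-d})$. Put $F_y(\xi)=\psi(\xi(y))S(\xi)$. For $y\neq z$, the expectation of $S$ times the displayed term is $\mu_I^y(F_y)-\mu^z_I(F_y)+O(n^{-d})$. The pairs $y=z$ contribute $O(n^{-d})$. So \eqref{ibp} and \eqref{paths} give
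\[
\E S^2\le Cn^{-d}+C\{n^{2-d}D(I)\}^{1/2}\{\E S^2+n^{-2d}\}^{1/2},
\]
and the claim follows. \epf

\subsection{Local entropy production}

Let $\Lambda(J|j)=J\log(J/j)-J+j$. By Girsanov's theorem for laws of finite entropy \cite{Leo}, under $Q$ the jumps from $x$ to $y$ have a predictable intensity $\lambda_{xy}(t)$, and
\begin{equation}\label{girs}
\int_0^{TN^2}\sum_x\sum_{y\sim x}\E\,\Lambda(\lambda_{xy}(t)|g_t(x))\,dt=H(Q|P)\le q\log N .
\end{equation}
We call $\E\Lambda(\lambda_{xy}|g_t(x))+\E\Lambda(\lambda_{yx}|g_t(y))$ the \emph{cost} of the bond $\{x,y\}$.

\begin{lemma}\label{lem:cacc}
The following holds for all tilts.
\begin{itemize}
\item[(a)] $\int_0^{TN^2}D_t(\T_N^d)\,dt\le CN^d$.
\item[(b)] Let $N^c\le L\le N^{1-c}$ and $w_n=L^{-1}e^{-n/L}$. Put $\mathcal H_t=\sum w_nH_t(B_n(x))$ and $\mathcal D_t=\sum w_nD_t(B_n(x))$, where the sums run over $0\le n<L\log^2N$. Then, in integrated form,
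\[
\frac{d}{dt}\mathcal H_t\le-\mathcal D_t+CL^{-2}\mathcal H_t+\mathsf k(t),\qquad\text{where }\mathsf k\geq0\text{ and }\int_0^{TN^2}\mathsf k\,dt\prec1 .
\]
\end{itemize}
\end{lemma}
\pf Let $B$ be a box or the torus, and let $f=\mu_B/\nu$. The derivative of $H_t(B)$ is the sum, over all transitions $\xi\to\xi'$ of the configuration in $B$, of the probability flux times $\log(f(\xi')/f(\xi))$. If $f$ has zeros, we replace $f$ by $f+\ee$ in the definition of the entropy. The upper bounds below then converge boundedly as $\ee\downarrow0$.

We use the inequality $Ju\le\Lambda(J|j)+j(e^u-1)$. Applied to $\pm u$, it gives
\begin{equation}\label{young}
(J-J')u\le\Lambda(J|j)+\Lambda(J'|j')+j(e^u-1)+j'(e^{-u}-1).
\end{equation}
Below, $J$ and $J'$ are the fluxes of a transition and of its reverse. The quantities $j$ and $j'$ are the same fluxes computed with $g$ in place of $\lambda$. By convexity, the terms $\Lambda(J|j)+\Lambda(J'|j')$ of one bond sum over $\xi$ to at most its cost.

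Consider first a bond $\{x,y\}\subset B$ and the transition $\xi+\delta_x\to\xi+\delta_y$. Here $j=\mu^x_B(\xi)$ and $j'=\mu^y_B(\xi)$, and the logarithm equals $\log(j'/j)$ by \eqref{ratio}. We apply \eqref{young} with $u=\frac12\log(j'/j)$. The bond contributes at most twice its cost minus $2\dd_B(x,y)^2$. Since $H_0(\T_N^d)\le CN^d$, this and \eqref{girs} prove (a).

Now let $B=B_n$ and $B'=B_{n+1}$, and consider a bond with $x\in B$ and $y\notin B$. For the transition $\xi\to\xi+\delta_x$,
\[
j=a(\xi)\mu_B(\xi),\qquad j'=\mu_B^x(\xi),\qquad\text{where }a(\xi)=\E\big[g(\eta(y))\,\big|\,\eta|_B=\xi\big].
\]
These are the marginals on $B$ of $\mu^y_{B'}$ and $\mu^x_{B'}$. Put
\[
\tilde a=a\vee N^{-2d-4},\qquad\tilde\jmath=\tilde a\mu_B,\qquad\theta=\log(\tilde a/\ph).
\]
The logarithm equals $\log(j'/\tilde\jmath)+\theta$, and $|\theta|\le C\log N$.

For the first summand, use \eqref{young} with $u=\frac12\log(j'/\tilde\jmath)$. The last two terms in \eqref{young} are then at most $\sqrt{j'}(\sqrt{\tilde\jmath}-\sqrt j)$. So this summand contributes at most twice the cost plus $CN^{-d-2}$.

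For the second summand, use \eqref{young} with $u=\theta/L$. We get
\begin{align*}
(J-J')\theta&\le L\{\Lambda(J|j)+\Lambda(J'|j')\}+(j-j')\theta+L^{-1}(j+j')\theta^2\\
&\le L\{\Lambda(J|j)+\Lambda(J'|j')\}+\tfrac L2(\sqrt j-\sqrt{j'})^2+9L^{-1}j\theta^2 .
\end{align*}
The second line uses $(j-j')\theta\le\frac L4(\sqrt j-\sqrt{j'})^2+\frac2L(j+j')\theta^2$, then $j+j'\le3j+2(\sqrt j-\sqrt{j'})^2$, and finally $24\theta^2\le L^2$.

Summed over $\xi$ and over the boundary bonds, the terms $(\sqrt j-\sqrt{j'})^2$ give at most $D(B')-D(B)$. Since $a$ is bounded, $a\theta^2\le C(a-\ph)^2$. By Pinsker's inequality, $\sum_\xi j\theta^2$ is therefore at most $C$ times the conditional relative entropy of $\eta(y)$ given $\eta|_B$. By superadditivity, these entropies sum over $y$ to at most $H(B')-H(B)$. Hence
\[
\frac d{dt}H(B_n)\le-2D(B_n)+\frac L2\{D(B_{n+1})-D(B_n)\}+\frac CL\{H(B_{n+1})-H(B_n)\}+\mathsf k_n .
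\]
Here $\mathsf k_n$ is twice the total cost, plus $L$ times the cost of the boundary bonds of $B_n$, plus $CN^{-2}$.

Multiply by $w_n$ and sum by parts, using $w_{n-1}-w_n\le2w_n/L$. The term at the upper end of the sum is negligible. Each bond is a boundary bond for at most one $n$, and $Lw_n\le1$. So \eqref{girs} gives (b). \epf

\subsection{Entropy in the absence of large clusters}

Let $B=B_n(x)$ and $B^+=B_{n+\ell}(x)$, and order $B$ lexicographically. Let $\mathsf p_y$ be the conditional law of $\eta(y)$ given the occupation numbers at the preceding sites of $B$. Put
\[
\mathsf h_y=\E\sum_k\big(\sqrt{\mathsf p_y(k)}-\sqrt{\nu(k)}\big)^2 .
\]

\begin{lemma}\label{lem:site}
$\mathsf h_y\le C\ell^{-d}\sum_{z\in I_\ell(y)}\dd_{B^+}(y,z)^2+C\,\E(g^\ell(y)-\ph)^2$.
\end{lemma}
\pf Let $u=\sqrt{\mathsf p_y/\nu}$. We have
\[
\sqrt{\nu(k)}\,(u(k)-u(0))=\sum_{i<k}\sqrt{\nu(k)/\nu(i)}\,\sqrt{\nu(i)}\,(u(i+1)-u(i)).
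\]
By \eqref{ratio} and Young's convolution inequality, $\mathrm{Var}_\nu(u)\le C\sum_i\nu(i)(u(i+1)-u(i))^2$. Also $\nu((u-1)^2)\le2\mathrm{Var}_\nu(u)$, because $\nu(u^2)=1$. Let $A$ consist of $y$ and the sites preceding it. Taking expectations and using \eqref{ratio} again,
\[
\mathsf h_y\le C\sum_{\xi\in\Z_+^A}\Big(\sqrt{\mu_A^y(\xi)}-\sqrt{\ph\mu_A(\xi)}\Big)^2 .
\]
The cube $I_\ell(y)$ is disjoint from $A$. So the average over $z\in I_\ell(y)$ of the marginals of $\mu^z_{B^+}$ on $A$ is the measure $\xi\mapsto\E[g^\ell(y);\eta|_A=\xi]$. Insert this measure by the triangle inequality, and use the convexity and contraction of the Hellinger distance. \epf

The entropy is not controlled by the Hellinger terms alone: a cluster has an entropy proportional to its mass, but contributes only $O(1)$ to $D$. The next lemma identifies the clusters that can be tolerated at scale $\ell$.

\begin{lemma}\label{lem:lsi}
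Let $\ell$ be a power of two. Suppose that $\eta_t(I)\prec j^{d-2}\ell^2$ for all cubes $I\subset B^+$ of side $j\le\ell$. Then, for all tilts,
\[
H(B)\prec\ell^2D(B^+)+\Gamma+1,\qquad\text{where }\Gamma=\sum_{y\in B^+}\E(g^\ell(y)-\ph)^2 .
\]
\end{lemma}
\pf Let $K=\lceil\log^2N\rceil$ and $M(I)=\sum_{y\in I\cap B}(\eta(y)-K)^+$. Since $\log(1/\nu(k))\le C(1+k)$, we have
\[
\Lambda(\mathsf p_y(k)|\nu(k))\le C(1+k)\big(\sqrt{\mathsf p_y(k)}-\sqrt{\nu(k)}\big)^2.
\]
The chain rule for the entropy and the exponential tail of $\nu$ then give
\[
H(B)\le CK\sum_y\mathsf h_y+C\,\E M(B)+1,\qquad\sum_{y\in B}\mu(\eta(y)>K)\le2\sum_y\mathsf h_y+1 .
\]
By Lemma \ref{lem:site} and \eqref{paths}, $\sum_y\mathsf h_y\le C(\ell^2D(B^+)+\Gamma)$. It remains to bound $\E M(B)$.

Cover $B$ by disjoint cubes $I_*$ of side $\ell$ taken from a grid. By averaging over the positions of the grid, we may assume that $\sum\ell^d\,\E(\av g_{I_*}-\ph)^2\le\Gamma$. Subdivide these cubes dyadically down to single sites. For large $N$ we have $g(k)-\ph\ge c$ when $k>K$. Hence, by telescoping,
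\[
cM(B)\le\sum_{y}M(\{y\})\big(g(\eta(y))-\ph\big)=\sum_{(I',I)}M(I')\big(\av g_{I'}-\av g_I\big)+\sum_{I_*}M(I_*)\big(\av g_{I_*}-\ph\big),
\]
where $(I',I)$ runs over the pairs formed by a dyadic cube $I'$ and its parent $I$.

Fix such a pair, let $j$ be the side of $I$, and put $F=M(I')$. For $y\in I'$ and $z\in I$,
\[
\E[Fg(\eta(y))]\le\mu_I^y(F)+C\mathbf 1_{\{y\in B\}}\mu(\eta(y)>K),\qquad\E[Fg(\eta(z))]\ge\mu^z_I(F).
\]
By hypothesis, $\E F^2\prec j^{d-2}\ell^2\,\E F$ up to a negligible error. So \eqref{ibp} and \eqref{paths} give, up to a negligible error,
\[
\E\big[F(\av g_{I'}-\av g_I)\big]_+\prec\ell\,\{D(I)\,\E F\}^{1/2}+\sum_{y\in I'\cap B}\mu(\eta(y)>K),
\]
where the subscript $+$ denotes the positive part of the expectation. Likewise $\E M(I_*)^2\prec\ell^d\,\E M(I_*)$ up to a negligible error. We sum over the cubes of each level by the Cauchy--Schwarz inequality, and then over the $O(\log N)$ levels. This yields
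\[
\E M(B)\prec\{\ell^2D(B^+)+\Gamma\}^{1/2}\{\E M(B)\}^{1/2}+\sum_y\mathsf h_y+1 ,
\]
which implies the claim. \epf

\section{Proofs}\label{sec:proofs}

We denote by $p_s=e^{s\Delta}$ the heat kernel of $\T_N^d$, and we put
\[
G_r=(r^{-2}-\Delta)^{-1}=\int_0^\infty e^{-s/r^2}p_s\,ds,\qquad\chi_r=r^{-2}G_r .
\]
These act by convolution, and $\chi_r$ is a probability kernel.

\subsection{A hydrodynamic limit with a polynomial rate}

We need a one-block estimate that is uniform across the critical density.

\begin{lemma}\label{lem:oneblock}
For each integer $m\ge2$ there is a family $\mathcal C$ of at most $m+1$ functions, bounded by $Cm^{C}$, with the following property. For any configuration and any cube, put $s=\av{k\wedge m^2}$ and $e=\sum_{\psi\in\mathcal C}|S_\psi|$. Then
\begin{gather}
\av g\le1+m^{-1}+e,\qquad|\av g-\Phi(s)|\le C(m^{-1}+e),\label{ob1}\\
\big|\av{k(g-1)-g}-(\av g-1)s\big|\le e+Cm^{-2}\av k .\label{ob2}
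\end{gather}
The constants depend only on $g$.
\end{lemma}
\pf Let $\psi(k)=\prod_{i\le k}\max\{1,g(i)/(1+m^{-1})\}$. By \eqref{g}, $1\le\psi\le Cm^b$. Moreover $g(k)\psi(k-1)\le(1+m^{-1})\psi(k)$. Hence $S_\psi\le(1+m^{-1}-\av g)\av\psi$, which gives the first inequality.

For $\ph\in\{1/m,\dots,1-1/m\}$, let $\psi$ be given by \eqref{sol} with $f(k)=k\wedge m^2-\bar\nu_\ph(k\wedge m^2)$. Then $0\le\psi\le Cm^C$. By \eqref{ratio}, $\bar\nu_\ph(k\wedge m^2)=R(\ph)+O(1/m)$. So \eqref{stein} gives
\[
s-R(\ph)=S_\psi+(\av g-\ph)\av\psi+O(1/m).
\]
Since $\Phi$ is non-decreasing and Lipschitz, $\av g\ge\ph$ implies $\Phi(s)\ge\ph-C(m^{-1}+e)$. In the same way, $\av g\le\ph$ implies $\Phi(s)\le\ph+C(m^{-1}+e)$. Using all these values of $\ph$, the bounds $0\le\Phi\le1$ and the first inequality, we obtain \eqref{ob1}.

Finally take $\psi(k)=k\wedge m^2$. The functions $k(g(k)-1)-g(k)$ and $g(k)\psi(k-1)-\psi(k)$ agree for $k\le m^2$, and their difference is bounded by \eqref{g}. This gives \eqref{ob2}. \epf

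Let $\iota$ be a fixed smooth mollifier rescaled to radius $N^{-1/4}$. Let $\bar\rho_t(x)$ and $\bar\sigma_t(x)$ be the values of $\iota*\rho$ and $\iota*\Phi(\rho)$ at $(t/N^2,x/N)$. These functions are bounded, their discrete gradients are $O(N^{-3/4})$, and $\bar\sigma\le1$. By \eqref{pde}, $\partial_t\bar\rho=\Delta\bar\sigma+O(N^{-3})$.

We also have
\begin{equation}\label{mismatch}
\int_0^{TN^2}\sum_x|\bar\sigma_t(x)-\Phi(\bar\rho_t(x))|\,dt\le CN^{d+2-1/8}.
\end{equation}
Indeed, $c(\Phi(\rho)-\Phi(\bar\rho))^2\le(\rho-\bar\rho)(\Phi(\rho)-\Phi(\bar\rho))$. Average this against $\iota$, keeping $\bar\rho=\bar\rho_t(x)$ fixed. Since $\rho-\bar\rho$ has average zero, we may replace $\Phi(\bar\rho)$ by $\bar\sigma$ on the right. So $(\bar\sigma-\Phi(\bar\rho))^2$ is at most $C$ times the $\iota$-average of $|\Phi(\rho)-\bar\sigma|$. By Poincar\'e's inequality, the space-time mean of the latter is $O(N^{-1/4})$.

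Let $G$ be the inverse of $-\Delta$ on functions of mean zero, extended by zero on constants. Put $n_0=\lceil N^{1/2}\rceil$ and
\[
\zeta_t=\eta_t-\bar\rho_t,\qquad\mathcal E_t=\sum_x\zeta_t(x)\,G\zeta_t(x)=\|\nabla G\zeta_t\|_2^2,\qquad U_t=\sum_x\big(g_t^{n_0}(x)-\bar\sigma_t(x)\big)^2 .
\]
By \eqref{I1} and conservation of mass, $|\sum_x\zeta_t(x)|\le CN^{d-\alpha}$. Thus, for any lattice function $F$,
\begin{equation}\label{dual}
\Big|\sum_x\zeta_t(x)F(x)\Big|\le\mathcal E_t^{1/2}\|\nabla F\|_2+CN^{-\alpha}\|F\|_1 .
\end{equation}

\begin{prop}\label{prop:energy}
There is $\alpha_1\in(0,\alpha]$, depending only on $g$, $d$ and $\alpha$, such that
\[
\sup_{t\le TN^2}\mathcal E_t+\int_0^{TN^2}U_t\,dt\prec N^{d+2-\alpha_1}.
\]
\end{prop}
\pf We first bound $\mathcal E_0$. Let $r=N^{1-\alpha/d}$. The $O(N^\alpha)$ Fourier modes with eigenvalue below $r^{-2}$ contribute at most $CN^{d+2-2\alpha}$ each, by \eqref{I1}. On the other modes $G\le2G_r$. By \eqref{Ginit} they contribute $\prec N^d(N^{2-\alpha}+r^2)$. So $\mathcal E_0\prec N^{d+2-\alpha/d}$.

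Stop the process when $\mathcal E$ reaches $N^{d+2}$. A jump from $x$ to $y$ changes $\mathcal E$ by
\[
2(G\zeta(y)-G\zeta(x))+(1-N^{-d})/d ,
\]
where the last term is the effective resistance across a bond of the torus. The martingale part of $\mathcal E$ therefore has jumps at most $CN^{d/2+1}$ and quadratic variation at most $CN^{d+4}$. So it is $\prec N^{d/2+2}$. The drift of $\mathcal E$ is at most
\[
-2\sum_x\big\{(\eta-\bar\rho)(g-\bar\sigma)-g\big\}(x)+CN^{d-\alpha}.
\]
Since $\bar\sigma\le1$, the expression in braces is, with $k=\eta(x)$, at least
\[
\{k(g(k)-1)-g(k)\}+(k\wedge m^2)(1-\bar\sigma)-\bar\rho\,(g(k)-\bar\sigma).
\]
The functions of $k$ appearing here are bounded by $Cm^2$. In the sum over $x$ we may therefore replace them by their averages over $I_{n_0}(x)$, with an error $O(m^2N^{-1/4})$ per site. By \eqref{ob2}, the result is at least
\[
(s-\bar\rho)(\av g-\bar\sigma)-e-Cm^{-2}\av k .
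\]
Now use \eqref{ob1}, the bound $s\le m^2\wedge\av k$, and $(s-\bar\rho)(\Phi(s)-\Phi(\bar\rho))\ge c(\Phi(s)-\Phi(\bar\rho))^2$. The last display is then at least
\[
c\,(\av g-\bar\sigma)^2-Cm^{-1}(1+\av k)-Cm^2\big(e+|\bar\sigma-\Phi(\bar\rho)|\big).
\]

We have $\sum_xD(I_{n_0}(x))\le n_0^dD(\T^d_N)$. So Lemmas \ref{lem:tilt}, \ref{lem:stein} and \ref{lem:cacc}(a) show that, for any given $\psi$,
\begin{equation}\label{Sglobal}
\frac1{N^{d+2}}\int_0^{TN^2}\sum_x|S_\psi|\,dt\prec\|\psi\|_\infty(n_0^{-d/2}+n_0/N)\prec\|\psi\|_\infty N^{-1/4}.
\end{equation}
Let $m$ be the integer part of a small power of $N$, so that $m^{C+3}\le N^{1/16}$ for the constant $C$ of Lemma \ref{lem:oneblock}. Together with \eqref{mismatch}, these estimates prove the claim up to the stopping time. In particular, w.o.p.\ the stopping time exceeds $TN^2$. \epf

\noindent\textbf{Proof of Proposition \ref{prop:global}}\ Part (a) follows from Proposition \ref{prop:energy} and \eqref{dual}.

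For (b) we have $\rho_c<\infty$. Keep $m$ as above, decreasing its exponent if necessary, and let $\ph=1+1/m$. Let $\tilde\nu$ be the probability on $\{0,\dots,m\}$ proportional to $\ph^k/g!(k)$. Its mean $\tilde R$ tends to $\rho_c$ by dominated convergence. Formula \eqref{sol}, with $\tilde\nu$ in place of $\bar\nu_\ph$ and with $\psi(k)=0$ for $k\ge m$, solves \eqref{stein} for $f(k)=(k-\tilde R)\mathbf 1_{\{k\le m\}}$. It satisfies $0\le\psi\le Cm^C$. By \eqref{ob1}, in a cube with no occupation number above $m$,
\[
\av k\le\tilde R+|S_\psi|+Cm^Ce .
\]
Choose a smooth $F\ge0$ with compact support in $O$ such that $\iint F(\rho-\rho_c)>0$. If no site of $O_N$ carries more than $m$ particles, then \eqref{Sglobal} shows that, outside a negligible event,
\[
\int_0^T\!\!\int F\,d\pi^N_{tN^2}\,dt\le\rho_c\iint F+o(1).
\]
This contradicts (a). \epf

\subsection{Evaporation of clusters}

From now on we use the parameters
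\[
\kappa=\frac{\alpha_1}{40(d+2)},\qquad L_0=N^{1-\kappa},\qquad\ell_0=\text{the power of two in }[N^{1-20\kappa},2N^{1-20\kappa}).
\]
By \eqref{morrey}, the function $G_r\eta$ controls the clusters that appear in Lemma \ref{lem:lsi}. It obeys a maximum principle, because a highly occupied site emits particles at a rate close to the critical one.

\begin{lemma}\label{lem:max}
Let $d\ge2$, $1\le r\le N$ and $h=N^\ee$. Let $W\ge0$ be a lattice function with $\Delta W\le2d$, and put $\mathsf M(t)=\max_x\{G_r\eta_t(x)-W(x)\}$. For each $t\ge h$ the following holds w.o.p. If $\mathsf M(t)\ge2h^2r^2$ and the maximum is attained at $x$, then
\begin{equation}\label{maxstep}
\mathsf M(t)\le\mathsf M(t-h)+\int_{t-h}^t\big\{\chi_rg_s(x)-1+h^{-1/3}\big\}\,ds .
\end{equation}
Moreover, $\mathsf M(t)\le\mathsf M(s)+Ch$ for $t-h\le s\le t$.
\end{lemma}
\pf The drift of $G_r\eta_s(x)$ is $\chi_rg_s(x)-g_s(x)$, which is bounded. We have $\|\nabla G_r\|_2^2\le G_r(0)\le C\log N$. So the increments of the martingale part within $[t-h,t]$ are $\prec h^{1/2}$, simultaneously for all $x$. This gives the last assertion.

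At a maximizer $x$ we have $\Delta G_r\eta_t(x)\le2d$. Hence
\[
\eta_t(x)=r^{-2}G_r\eta_t(x)-\Delta G_r\eta_t(x)\ge2h^2-2d .
\]
W.o.p.\ no site receives more than $h^2/2$ particles during $[t-h,t]$. Thus $\eta_s(x)\ge h^2$ and $g_s(x)\ge1-b/h^2$ throughout this interval. Since $\mathsf M(t)-\mathsf M(t-h)\le G_r\eta_t(x)-G_r\eta_{t-h}(x)$, inequality \eqref{maxstep} follows. \epf

To apply the lemma at scale $\ell_0$, we bound $\chi_{\ell_0}g$ in terms of $U$. In the integral defining $\chi_{\ell_0}$, the times $s\le\ell_0^2N^{-20\kappa}$ carry mass at most $N^{-20\kappa}$. The remaining part of the kernel is bounded by $CN^{-d+30\kappa d}$. Also $|\chi_{\ell_0}(g-g^{n_0})|\le Cn_0/\ell_0$, by \eqref{Gfacts}. Therefore
\begin{equation}\label{V}
\|\chi_{\ell_0}(g_t-\bar\sigma_t)\|_\infty\le CN^{-20\kappa}+CV_t,\qquad V_t:=N^{15\kappa d}(U_t/N^d)^{1/2},\qquad\int_0^{TN^2}V_t\,dt\prec\ell_0^2 ,
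\end{equation}
where the last bound follows from Proposition \ref{prop:energy} and the choice of $\kappa$.

\begin{lemma}\label{lem:evap}
Let $d\ge2$, $1\le r\le\ell_0$, $L_0^2\le t_0\le TN^2$ and $x_0\in\T_N^d$. Suppose that, for some constant $c_0>0$,
\begin{equation}\label{Ev}
\int_{t_0-L_0^2}^{t_0}\max_{|x-x_0|\le L_0}\big(\chi_rg_s(x)-1+c_0\big)^+ds\prec r^2 .
\end{equation}
Then $G_r\eta_{t_0}(x_0)\prec r^2$.
\end{lemma}
\pf We first show that, uniformly in $t$,
\begin{equation}\label{depth}
\|G_r\eta_t\|_\infty\le\|G_{\ell_0}\eta_t\|_\infty\prec N^{2-3\kappa}.
\end{equation}
Use Lemma \ref{lem:max} at scale $\ell_0$, with $W=0$ and $h=N^{10\kappa}$, at the times in $h\Z_+$. Sum \eqref{maxstep} starting from the last such time at which $\mathsf M<2h^2\ell_0^2$, or from time $0$ if there is none. By \eqref{Ginit}, \eqref{V} and $\bar\sigma\le1$, we get
\[
\mathsf M(t)\prec N^{2-\alpha}+h^2\ell_0^2+N^{2-20\kappa}+N^2h^{-1/3}\prec N^{2-3\kappa}.
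\]

Now use Lemma \ref{lem:max} at scale $r$, with $W(x)=\mathrm{dist}(x,x_0)^2$ and $h=N^\ee$, at the times in $(t_0-h\Z_+)\cap[t_0-L_0^2,t_0]$. By \eqref{depth}, whenever $\mathsf M\ge0$ the maximizer is within distance $L_0$ of $x_0$. So each time that $\mathsf M(t)\ge2h^2r^2$, the increment $\mathsf M(t)-\mathsf M(t-h)$ is at most $-c_0h/2$ plus the corresponding part of the integral \eqref{Ev}.

This cannot happen at all the times considered, because $L_0^2=N^{2-2\kappa}$ exceeds both $N^{2-3\kappa}$ and $r^2$ by a power of $N$. Summing from the last time at which $\mathsf M<2h^2r^2$, we find that, w.o.p.,
\[
G_r\eta_{t_0}(x_0)\le\mathsf M(t_0)\le3N^{2\ee}r^2 .
\]
Since $\ee$ is arbitrary, the lemma follows. \epf

\subsection{From one scale to the next}

We consider base points $(t_0,x_0)\in\K_N$, where $\K\subset\F$ is compact. For such a point we put
\[
\varrho=\rho_N(t_0,x_0),\qquad\ph=\Phi(\varrho),\qquad\nu=\nu_\varrho,
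\]
and entropies are taken with respect to this $\nu$. All statements are uniform over $\K_N$, for every compact $\K\subset\F$. We may thus also use them at the base points $(t,x)$ with $|x-x_0|\le2L_0$ and $|t-t_0|\le L_0^2$. At these points $\rho_N=\varrho+O(N^{-\kappa})$, since $\rho$ is smooth on $\F$.

Let $\ell$ be a power of two. We say that $\mathcal S(\ell,\delta)$ holds if, at all base points,
\begin{gather}
\ell^{-2}\int_{t_0-\ell^2}^{t_0}\big(g_s^\ell(x_0)-\ph\big)^2ds\prec\delta^2,\label{G}\\
\eta_{t_0}(I)\prec j^{d-2}\ell^2\qquad\text{for all cubes $I\ni x_0$ of side }j\le\ell .\label{M}
\end{gather}
For $d\ge2$, \eqref{M} follows from \eqref{Ev} with $r=\ell$, by Lemma \ref{lem:evap} and \eqref{morrey}. For $d=1$ it follows from the bound $\eta^\ell\prec1$.

\begin{lemma}\label{lem:base}
$\mathcal S(\ell_0,N^{-\kappa})$ holds.
\end{lemma}
\pf Near the base point, $\bar\sigma=\ph+O(N^{-\kappa})$. Averaging $g^{n_0}$ instead of $g$ over a cube of side $\ell_0$ makes an error $O(n_0/\ell_0)$. Hence
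\[
\big(g_s^{\ell_0}(x_0)-\ph\big)^2\le CN^{-2\kappa}+C\ell_0^{-d}U_s,
\]
and \eqref{G} follows from Proposition \ref{prop:energy}.

By \eqref{V}, condition \eqref{Ev} holds with $r=\ell_0$ and $c_0=(1-\ph)/2$. For $d=1$, apply \eqref{dual} to a tent function of width $4\ell_0$. This gives $\eta^{\ell_0}\prec1+(N^{3-\alpha_1}/\ell_0^3)^{1/2}\prec1$. \epf

\begin{lemma}\label{lem:ent}
Let $N^{\kappa/d}\le\ell\le\ell_0$ and $\delta\ge N^{-\kappa}\vee\ell^{-d/2}$, and put $\hat\ell=\lceil\ell\log^2N\rceil$. If $\mathcal S(\ell,\delta)$ holds, then for all tilts
\begin{equation}\label{H}
\sup_{|s-t_0|\le\hat\ell^2}H_s(B_{\hat\ell}(x_0))+\int_{|s-t_0|\le\hat\ell^2}D_s(B_{\hat\ell}(x_0))\,ds\prec\ell^d\delta^2 .
\end{equation}
\end{lemma}
\pf Fix a small $\ee>0$, and apply Lemma \ref{lem:cacc}(b) with $L=\lceil\ell N^\ee\rceil$ and centre $x_0$. Let $\Gamma_t$ be the sum over $n$, with the weights $w_n$, of the quantities $\Gamma$ that Lemma \ref{lem:lsi} attaches to the boxes $B_n(x_0)$. Shifting $n$ by $\ell$ changes $w_n$ by a bounded factor. So \eqref{M} and Lemma \ref{lem:lsi} give, for large $N$,
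\[
\mathcal H_t\le N^\ee(\ell^2\mathcal D_t+\Gamma_t+1).
\]
Since $N^\ee\ell^2/L^2\to0$, we deduce that
\[
\frac d{dt}\mathcal H_t+L^{-2}\mathcal H_t+\frac12\mathcal D_t\le CN^\ee L^{-2}(\Gamma_t+1)+\mathsf k(t).
\]
By \eqref{G} and Lemma \ref{lem:tilt}, the average of $\Gamma_t$ over any time interval of length $\ell^2$ near $t_0$ is $\prec L^d\delta^2$.

Multiply the inequality by $e^{t/L^2}$ and integrate from the time $t_0-L^2\log^2N$. The initial term is negligible, since $\mathcal H\le CN^d$. We find that $\mathcal H_s$ for $|s-t_0|\le L^2$, and the integral of $\mathcal D_s$ over this interval, are $\prec N^\ee L^d\delta^2$. Finally $\hat\ell\le L$, $H_s(B_L)\le C\mathcal H_s$ and $D_s(B_L)\le C\mathcal D_s$. Since $\ee$ is arbitrary, \eqref{H} follows. \epf

\begin{lemma}\label{lem:step}
Let $0<\beta\le\kappa/d^2$. Let $r\le\ell$ be powers of two in $[N^{\kappa/d},\ell_0]$ with $\ell/r\le N^\beta$, and let $N^{-\kappa}\vee\ell^{-d/2}\le\delta\le N^{-2d\beta}$. Then $\mathcal S(\ell,\delta)$ implies $\mathcal S(r,\delta+N^{d^2\beta}r^{-d/2})$.
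\end{lemma}
\pf We work with a tilt, and we write $H_s$ and $D_s$ for the quantities in \eqref{H}.

\emph{Step 1: clusters.} By \eqref{H}, \eqref{quad} and Lemma \ref{lem:tilt}, for $r/\log N\le r'\le r$ and $|t-t_0|\le\ell^2$,
\begin{equation}\label{crude}
g^{r'}_t(x_0)-\ph\prec N^{d\beta/2}\delta\le N^{-\beta}.
\end{equation}
We use this with $r'=\lceil r/\log N\rceil$ at all nearby base points. By \eqref{Gfacts}, $\chi_rg=\chi_rg^{r'}+O(1/\log N)$. So, with $c_0=(1-\ph)/2$, the integrand in \eqref{Ev} vanishes w.o.p.\ at each fixed time. Its integral then has negligible expectation, and \eqref{Ev} holds. For $d=1$, \eqref{H} and \eqref{lin} give $\eta^r\prec1$. This proves \eqref{M} at scale $r$.

\emph{Step 2: the nonlinear term.} Let $a=\Phi'(\varrho)$ and $v(k)=g(k)-\ph-a(k-\varrho)$, and let $\psi$ be given by \eqref{sol} with $f=v$. Then $|\psi(k)|\le C(1+k)$. Moreover
\[
\ph\,\nu(\psi)=\nu(kv)=\ph-a\,\mathrm{Var}_\nu(k)=0 .
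\]
Put $K=\lceil\log^2N\rceil$ and $\tilde\psi(k)=\psi(k\wedge K)$. Then $\|\tilde\psi\|_\infty\le CK$, and $\nu(\tilde\psi)$ is negligible. By \eqref{stein}, on a cube $I$ of side $n$,
\[
|\av v|\le|S_{\tilde\psi}|+|\av g-\ph|\,|\av{\tilde\psi}|+C\av{k\mathbf 1_{\{k>K\}}}.
\]
So Lemma \ref{lem:stein} and \eqref{quad} give
\[
\E|\av v|\prec n^{-d/2}+\{n^{2-d}D(I)\}^{1/2}+n^{-d}H(I).
\]
Let $n$ be the power of two in $[rN^{-d\beta},2rN^{-d\beta})$, and write $v_s(y)=v(\eta_s(y))$. Split $I_r(y)$ into cubes of side $n$ and use superadditivity. For $y\in B_{\hat\ell/2}(x_0)$ we get
\[
\E|v_s^r(y)|\prec n^{-d/2}+nr^{-d/2}D_s^{1/2}+r^{-d}H_s .
\]
By \eqref{H}, the average of the right-hand side over any time interval of length $r^2$ contained in $[t_0-2\ell^2,t_0]$ is $\prec\omega$, where
\[
\omega=n^{-d/2}+N^{-d\beta/2}\delta+N^{d\beta}\delta^2 .
\]

\emph{Step 3: the linear equation.} The drift of $\eta_s-\varrho$ is $a\Delta(\eta_s-\varrho)+\Delta v_s$. For $t\in[t_0-r^2,t_0]$, Duhamel's formula gives
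\[
\eta_t^r(x_0)-\varrho=p_{a\ell^2}(\eta^r_{t-\ell^2}-\varrho)(x_0)+\mathfrak m_t+\int_0^{\ell^2}\Delta p_{as}v^r_{t-s}(x_0)\,ds .
\]
Here $\mathfrak m_t$ is the terminal value of a martingale with jumps $O(r^{-d})$. Its quadratic variation is at most
\[
C\int_0^\infty\|\nabla p_{as}F\|_2^2\,ds\le C\|F\|_2^2=Cr^{-d},\qquad F=r^{-d}\mathbf 1_{I_r(x_0)} .
\]
So $\mathfrak m_t\prec r^{-d/2}$. The first term of Duhamel's formula is a linear statistic with coefficients $O(\ell^{-d})$, whose part outside $B_{\hat\ell}(x_0)$ is negligible. By \eqref{H}, \eqref{lin} and Lemma \ref{lem:tilt}, it is $\prec\delta$.

Put $X_t=g^r_t(x_0)-\ph=a(\eta^r_t(x_0)-\varrho)+v^r_t(x_0)$. We have shown that $X_t=X_t'+X_t''$, where
\[
X'_t\prec\delta+r^{-d/2},\qquad X_t''=v_t^r(x_0)+a\int_0^{\ell^2}\Delta p_{as}v^r_{t-s}(x_0)\,ds .
\]
By \eqref{heat}, $\int_0^{\ell^2}\|\Delta p_{as}\|_1ds\le C\log N$. So Step 2 shows that the average of $\E|X_t''|$ over $[t_0-r^2,t_0]$ is $\prec\omega$.

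Now $X^2\le(X')^2+2|X||X''|$, and $|X|$ is bounded by \eqref{crude}. Hence
\[
r^{-2}\int_{t_0-r^2}^{t_0}\E X_t^2\,dt\prec\delta^2+r^{-d}+N^{d\beta/2}\delta\,\omega\prec\delta^2+N^{(d+d^2)\beta}r^{-d}.
\]
In the last step we used $N^{3d\beta/2}\delta\le1$ and $N^{d\beta/2}\delta n^{-d/2}\le\delta^2+N^{d\beta}n^{-d}$. Since $d+d^2\le2d^2$, Lemma \ref{lem:tilt} gives \eqref{G} at scale $r$. \epf

\subsection{The local law of large numbers}

From now on, $r$ is the power of two in $[N^{\kappa/d},2N^{\kappa/d})$.

\begin{prop}\label{prop:key}
At all base points and for all tilts,
\[
\sup_{|s-t_0|\le r^2}H_s(B_r(x_0))+\int_{|s-t_0|\le r^2}D_s(B_r(x_0))\,ds\prec1 .
\]
\end{prop}
\pf Fix a small $\beta>0$. Join $\ell_0$ to $r$ by a decreasing sequence of powers of two, with consecutive ratios at most $N^\beta$ and with a number of terms that does not depend on $N$. By Lemmas \ref{lem:base} and \ref{lem:step} and induction, at each scale $\ell$ of the sequence $\mathcal S(\ell,\delta_\ell)$ holds with
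\[
\delta_\ell=N^{-\kappa}+N^{d^2\beta}\ell^{-d/2}.
\]
The condition $\delta_\ell\le N^{-2d\beta}$ is satisfied when $\beta$ is small, because $\ell^{-d/2}\le N^{-\kappa/2}$. By Lemma \ref{lem:ent}, the quantity in the statement is $\prec r^d\delta_r^2\prec N^{2d^2\beta}$. Since $\beta$ is arbitrarily small, the claim follows. \epf

\noindent\textbf{Proof of Theorem \ref{thm:LLN}}\ By Proposition \ref{prop:key}, \eqref{lin} and Lemma \ref{lem:tilt},
\[
\eta^\ell_{t_0}(x_0)-\varrho\prec\ell^{-d/2}\qquad\text{for all }\ell\le r .
\]
Take a union bound over $\ell$, over $x_0$, and over $t_0$ in a grid of mesh $N^{-d}$. Between two consecutive grid times, the number of jumps in the whole torus is $\prec1$. These jumps change $\eta^\ell$ by $\prec\ell^{-d}$, while $\rho_N$ changes by $O(N^{-d-2})$. \epf

\subsection{Local equilibrium at a fixed time}

\noindent\textbf{Proof of Theorem \ref{thm:LE}}\ We work under $P$. Put $s_0=r^{1/2}$, and let $\Psi$ be a function of the configuration in $B_n(x_0)$ with $|\Psi|\le1$. We may assume that $n\le r/2$.

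\emph{Step 1: local equilibrium on average over a short time.} Apply Lemma \ref{lem:site} to $B=B_n(x_0)$, with $\ell=\lceil s_0^{1/4}\rceil$. Bounding $\dd^2$ along a single path and using \eqref{quad}, we get at time $s$
\[
\mathsf h_y\le C\ell D_s(B_r(x_0))+C\ell^{-d}\big(1+H_s(B_r(x_0))\big).
\]
Replacing the conditional laws $\mathsf p_y$ by $\nu$ one site at a time shows that $\|\mu_B-\nu\|_{TV}\le\sum_y\mathsf h_y^{1/2}$. Proposition \ref{prop:key} then gives
\begin{equation}\label{avg}
s_0^{-1/2}\int_0^{s_0^{1/2}}\big|\E\Psi(\eta_{t_0+s})-\nu(\Psi)\big|\,ds\prec n^ds_0^{-1/8}.
\end{equation}

\emph{Step 2: localization.} Let $\mathcal L$ be the generator of the ZRP in $B_r(x_0)$, with all jumps across the boundary suppressed. It is bounded, self-adjoint and non-positive on $L^2(\nu)$. Let $f$ be the density, with respect to $\nu$, of the law of $\eta_{t_0-s_0}$ in this box.

Construct both processes from the same marked Poisson clocks, of rate $\|g\|_\infty$ on each oriented bond. A discrepancy can reach $B_n(x_0)$ within time $2s_0$ only if the clocks ring in order along a path of length $k=r/2$ that starts at the boundary. This has probability at most $Cr^d(Cs_0)^k/k!$, which is negligible. Hence, up to a negligible error,
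\[
\E\Psi(\eta_{t_0-s_0+s})=\nu\big(f\,e^{s\mathcal L}\Psi\big)\qquad\text{for }0\le s\le2s_0 .
\]

\emph{Step 3: regularity in time.} Let $\Theta=s_0^{1/4}$ and $f_1=f\mathbf 1_{\{f\le e^\Theta\}}$. By Proposition \ref{prop:key},
\[
\nu(f-f_1)\le\big(1+H_{t_0-s_0}(B_r(x_0))\big)/\Theta\prec s_0^{-1/4}.
\]
The function $F(z)=\nu(f_1e^{z\mathcal L}\Psi)$ is entire. On the half-plane $\mathrm{Re}\,z\ge0$ it is bounded by $\|f_1\|_{L^2(\nu)}\le e^{\Theta/2}$. On the positive real axis it is bounded by $1$. The three lines theorem, in the variable $\log z$, gives
\[
|F(z)|\le\exp(\Theta|\arg z|/\pi)\qquad\text{for }|\arg z|\le\pi/2 .
\]
So $F$ is bounded by a constant on the disc of radius $s/(2\Theta)$ around any $s>0$. By Cauchy's estimate, $|F'(s)|\le C\Theta/s$. Together with Step 2, this shows that
\[
\big|\E\Psi(\eta_{t_0+s})-\E\Psi(\eta_{t_0})\big|\prec s_0^{-1/4}+\Theta s_0^{-1/2}\prec s_0^{-1/4}\qquad\text{for }0\le s\le s_0^{1/2}.
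\]

Combining this with \eqref{avg}, we obtain $|\E\Psi(\eta_{t_0})-\nu(\Psi)|\prec n^dN^{-\kappa/(16d)}$, uniformly in $\Psi$ and in the base point. The theorem follows for any $\gamma<\kappa/(16d(d+1))$. \epf

\noindent\textbf{Proof of Corollary \ref{cor}}\ Truncate $\Psi$ to the set where all the occupation numbers on which it depends are at most $N^\ee$. By Theorem \ref{thm:LLN}, the bound $CN^d$ on the number of particles and \eqref{ratio}, both expectations change by a negligible amount. The truncated function is $O(N^{C\ee})$, so the claim follows from Theorem \ref{thm:LE} with $\ee$ small. \epf

\appendix
\section{Heat kernel and entropy estimates}

The heat kernel of the torus satisfies the following standard random walk estimates; see \cite{LL}:
\begin{equation}\label{heat}
\|\nabla p_s\|_1\le C(1+s)^{-1/2},\qquad\|\Delta p_s\|_1\le C(1+s)^{-1},\qquad\|p_s\|_\infty\le C(1+s)^{-d/2}+CN^{-d}.
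\end{equation}
If $s\le C\ell^2$, the mass of $p_s$ at distance more than $c\ell\log^2N$ is negligible. If $j^2\le s\le2j^2$, then $p_s(y)\ge cj^{-d}$ for $|y|_\infty\le j$. For $F\ge0$, $p_sF$ is at most $C$ times the largest average of $F$ over cubes of side $\lceil\sqrt s\rceil\wedge N$.

Integrating against $e^{-s/r^2}ds$, with $1\le r\le N$, we obtain the following. First,
\begin{equation}\label{Gfacts}
\|\nabla\chi_r\|_1\le C/r,\qquad G_r(0)\le C\log N\quad\text{if }d\ge2,
\end{equation}
and the mass of $\chi_r$ at distance more than $r\log^2N$ is negligible. Second,
\begin{equation}\label{morrey}
\eta(I)\le Cj^{d-2}G_r\eta(x)\qquad\text{for every cube $I\ni x$ of side }j\le r .
\end{equation}
Third, under \eqref{I2},
\begin{equation}\label{Ginit}
\|G_r\eta_0\|_\infty\prec N^{2-\alpha}+r^2 .
\end{equation}

Let $\nu=\bar\nu_\ph$, with $\ph$ in a compact subset of $(0,1)$. Let $I$ be a cube, and let $H=H(\mu_I|\nu)$. We use the entropy inequality $\E X\le H+\log\nu(e^X)$. If $|c_y|\le1$, then $\log\nu(\exp\{\theta\sum_Ic_y(\eta(y)-R(\ph))\})\le C|I|\theta^2$ for small $|\theta|$. Optimizing in $\theta$ gives
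\begin{equation}\label{lin}
\E\Big|\sum_{y\in I}c_y\big(\eta(y)-R(\ph)\big)\Big|\le C\{|I|(H+1)\}^{1/2}+C(H+1).
\end{equation}
For bounded $f$ and $K=\lceil\log^2N\rceil$ we also have
\begin{equation}\label{quad}
\E\big(\av f_I-\nu(f)\big)^2\le C\|f\|_\infty^2\frac{H+1}{|I|},\qquad\E\av{k\mathbf 1_{\{k>K\}}}_I\le C\,\frac{H+1}{|I|}.
\end{equation}
The first bound follows from Hoeffding's inequality. The second holds because, by \eqref{ratio}, for small $\theta>0$ the $\nu$-expectation of $\exp\{\theta\sum_I\eta(y)\mathbf 1_{\{\eta(y)>K\}}\}$ is bounded.

\begin{thebibliography}{99}
\bibitem{AL} M. Avellaneda and F.-H. Lin. Compactness methods in the theory of homogenization. \emph{Comm. Pure Appl. Math.} 40, 1987.
\bibitem{BC} H. Brezis and M. G. Crandall. Uniqueness of solutions of the initial-value problem for $u_t-\Delta\varphi(u)=0$. \emph{J. Math. Pures Appl.} 58, 1979.
\bibitem{BX} T. C. Brown and A. Xia. Stein's method and birth-death processes. \emph{Ann. Probab.} 29, 2001.
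\bibitem{CY} C.-C. Chang and H.-T. Yau. Fluctuations of one dimensional Ginzburg--Landau models in nonequilibrium. \emph{Comm. Math. Phys.} 145, 1992.
\bibitem{EY} L. Erd\H{o}s and H.-T. Yau. \emph{A Dynamical Approach to Random Matrix Theory}. AMS, 2017.
\bibitem{Evans} M. R. Evans. Phase transitions in one-dimensional nonequilibrium systems. \emph{Braz. J. Phys.} 30, 2000.
\bibitem{Fathi} M. Fathi. A two-scale approach to the hydrodynamic limit, part II: local Gibbs behavior. \emph{ALEA} 10, 2013.
\bibitem{Fritz} J. Fritz. On the diffusive nature of entropy flow in infinite systems: remarks to a paper by Guo--Papanicolau--Varadhan. \emph{Comm. Math. Phys.} 133, 1990.
\bibitem{GGM} A. Giunti, C. Gu and J.-C. Mourrat. Quantitative homogenization of interacting particle systems. \emph{Ann. Probab.} 50, 2022.
\bibitem{GSS} S. Grosskinsky, G. M. Sch\"utz and H. Spohn. Condensation in the zero range process: stationary and dynamical properties. \emph{J. Stat. Phys.} 113, 2003.
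\bibitem{GOVW} N. Grunewald, F. Otto, C. Villani and M. G. Westdickenberg. A two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic limit. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 45, 2009.
\bibitem{GPV} M. Z. Guo, G. C. Papanicolaou and S. R. S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions. \emph{Comm. Math. Phys.} 118, 1988.
\bibitem{JLQY} E. Janvresse, C. Landim, J. Quastel and H.-T. Yau. Relaxation to equilibrium of conservative dynamics I: zero-range processes. \emph{Ann. Probab.} 27, 1999.
\bibitem{JLS} M. Jara, C. Landim and S. Sethuraman. Nonequilibrium fluctuations for a tagged particle in mean-zero one-dimensional zero-range processes. \emph{Probab. Theory Related Fields} 145, 2009.
\bibitem{JM} M. Jara and O. Menezes. Non-equilibrium fluctuations of interacting particle systems. arXiv:1810.09526.
\bibitem{KL} C. Kipnis and C. Landim. \emph{Scaling Limits of Interacting Particle Systems}. Springer, 1999.
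\bibitem{Kos} E. Kosygina. The behavior of the specific entropy in the hydrodynamic scaling limit. \emph{Ann. Probab.} 29, 2001.
\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva. \emph{Linear and Quasi-linear Equations of Parabolic Type}. AMS, 1968.
\bibitem{Landim} C. Landim. Conservation of local equilibrium for attractive particle systems on $\Z^d$. \emph{Ann. Probab.} 21, 1993.
\bibitem{LSe} C. Landim and S. Sethuraman. Non-equilibrium fluctuations of gradient exclusion processes in dimension $d\le3$. arXiv:2609.37897.
\bibitem{LL} G. F. Lawler and V. Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.
\bibitem{Leo} C. L\'eonard. Girsanov theory under a finite entropy condition. \emph{S\'eminaire de Probabilit\'es XLIV}, 2012.
\bibitem{LS} M. Loulakis and M. G. Stamatakis. Generalized Young measures and the hydrodynamic limit of condensing zero range processes. arXiv:1910.00493.
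\bibitem{MMM} D. Marahrens, A. Menegaki and C. Mouhot. A consistency-stability approach to scaling limits of zero-range processes. arXiv:2412.16714.
\bibitem{SH} G. M. Sch\"utz and R. J. Harris. Hydrodynamics of the zero-range process in the condensation regime. \emph{J. Stat. Phys.} 127, 2007.
\bibitem{Stam} M. G. Stamatakis. Hydrodynamic limit of mean zero condensing zero range processes with sub-critical initial profiles. \emph{J. Stat. Phys.} 158, 2015.
\bibitem{Stein} E. M. Stein. \emph{Topics in Harmonic Analysis Related to the Littlewood--Paley Theory}. Princeton University Press, 1970.
\bibitem{Vaz} J. L. V\'azquez. \emph{The Porous Medium Equation: Mathematical Theory}. Oxford University Press, 2007.
\bibitem{Yau} H.-T. Yau. Relative entropy and hydrodynamics of Ginzburg--Landau models. \emph{Lett. Math. Phys.} 22, 1991.
\end{thebibliography}
\end{document}
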